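\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\om}{\omega}
\newcommand{\var}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
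\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Complete K\"ahler manifolds of finite volume]
{Compactification of complete K\"ahler manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete K\"ahler manifold of finite volume, with bounded
curvature and uniformly negative Ricci curvature, is quasi-projective.
No hypothesis is made on its topology or on its ends.
If only the Ricci curvature is assumed bounded and negative, the conclusion
holds in dimension at most five, and in every dimension outside an analytic
set of codimension two. As applications, finite volume quotients of bounded
pseudoconvex domains are quasi-projective, and the volumes of complete
K\"ahler--Einstein manifolds of a given dimension form a well-ordered set.
The proof combines Bergman kernels of pluricanonical bundles with a
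finiteness argument for monomial valuations.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\section{Introduction}\label{s0}

Arithmetic quotients of bounded symmetric domains are quasi-projective, by the
theorem of Baily and Borel. Yau's compactification problem (cf.\ \cite{Y82})
asks whether differential geometry alone accounts for this: is a complete
K\"ahler manifold of finite volume, with bounded curvature and negative Ricci
curvature, Zariski open in a projective variety? K\"ahler--Einstein manifolds
form the central case.

Siu and Yau \cite{SY} gave a positive answer when the Riemannian sectional
curvature is pinched between two negative constants. Nadel and Tsuji \cite{NT}
and Yeung \cite{Ye} obtained compactifications under pseudoconcavity
assumptions. The general theorem in this direction is due to Mok \cite{Mok89}
for surfaces and to Mok and Zhong \cite{MZ} in all dimensions. It gives a positive
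answer provided that the manifold has \emph{finite topological type}.
This is a necessary condition, but one would like to deduce it from the
geometry. As far as we know, it has remained open whether this is possible, and
whether the bound on the full curvature tensor is needed.

These questions are closely tied to Bergman kernels. Ma and Marinescu
\cite[\S 3.5]{MM} established the asymptotic expansion of the Bergman kernel of
the pluricanonical bundles on complete K\"ahler manifolds with uniformly negative
Ricci curvature. From it they derived the inequality of Nadel and Tsuji, which bounds
the volume by the growth of the spaces of $L^2$ pluricanonical forms. In this paper we
start from finite volume and use those forms to recover the manifold as an algebraic
variety.

Let $(X,\om)$ be a connected K\"ahler manifold of complex dimension $n$. Our
standing assumption is that, for some $C_0>0$,
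\begin{equation}\label{0.1}
\om\ \text{is complete},\qquad \int_X\om^n<\infty,\qquad
-C_0\,\om\leqslant\Ric(\om)<0 .
\end{equation}
It holds for every complete K\"ahler--Einstein metric of finite volume with negative
Einstein constant. Our first result answers Yau's question when the
Ricci curvature is uniformly negative.

\begin{thm}\label{t0.1}
Assume \eqref{0.1}. Suppose that $\Ric(\om)\leqslant-c_0\,\om$ for some $c_0>0$,
and that the holomorphic sectional curvature of $\om$ is bounded above. Then $X$ is
biholomorphic to a quasi-projective manifold.
\end{thm}

The second result involves no curvature other than the Ricci curvature.

\begin{thm}\label{t0.2}
Assume \eqref{0.1}. There exist a closed analytic set $S\subset X$ of codimension at
least two, a projective manifold $Z$ and a reduced simple normal crossing divisor $D$
on $Z$, such that $K_Z+D$ is big and
\begin{equation}\label{0.2}
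X\smallsetminus S\ \text{ is biholomorphic to }\ Z\smallsetminus D .
\end{equation}
The whole of $X$ is quasi-projective in each of the following cases:
\begin{itemize}
\item[(a)] $n\leqslant5$;
\item[(b)] $X$ is Kobayashi hyperbolic;
\item[(c)] the even Betti numbers of $X$ are finite;
\item[(d)] the pair $(Z,D)$ constructed in the proof has a log minimal model.
\end{itemize}
\end{thm}

Case (c) contains the theorem of Mok and Zhong and removes its curvature bound.
Case (b) applies to metrics with negatively pinched holomorphic sectional curvature
and to quotients of bounded pseudoconvex domains (Corollary \ref{t4.3}).
In every dimension, \eqref{0.1} implies that $\pi_1(X)$ is finitely presented, and
the integral of $(-\Ric(\om)/2\pi)^n$ equals the volume of $K_Z+D$
(Theorem \ref{t4.1}). The lower bound on the Ricci curvature cannot be omitted
(Remark \ref{t4.4}).

We do not prove that \eqref{0.1} alone forces $X$ to be quasi-projective when
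$n\geqslant6$. By (d), this would follow from the existence of log minimal models,
which by \cite{Ha} follows in turn from the non-vanishing conjecture for projective
manifolds. (A canonical non-vanishing hypothesis also appears in \cite{LMMQ}, where
it is related to recently announced results on abundance. We do not use those results.)

Let us describe the method. The first step is to embed Zariski open subsets of $X$ in
algebraic varieties by a Siegel type argument, and to prove that their images are
Zariski open. This plan goes back to Mok \cite{Mok84}, Demailly \cite{De85} and
\cite{MZ}. We carry it out with Ricci bounds only. Logarithmic forms show
that the image misses only finitely many divisors. The Bergman kernel then bounds the
volume form of $\om$, and a Schwarz lemma argument in the spirit of Mok and Yau
\cite{MY} excludes any further boundary point. This makes $X$ a smooth scheme locally
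of finite type.

The second step, which replaces the topological hypothesis, is to prove that this
scheme is of finite type. A prime divisor of $X$ lying outside a quasi-projective open
subset turns out to define a \emph{monomial} valuation. Its weights form a point of
$\bN^k$, and Dickson's lemma shows that there are only finitely many such divisors.
Subvarieties of higher codimension give valuations which need not be monomial.
Multiplier ideals show that they differ from monomial ones by holomorphic discs of
small area, and an upper curvature bound prevents such discs from bubbling.

The paper is arranged as follows. Section \ref{s1} contains the estimates for
pluricanonical forms. In Section \ref{s2} we construct the algebraic structure of $X$.
Theorems \ref{t0.1} and \ref{t0.2} are proved in Section \ref{s3}, and Section \ref{s4}
is devoted to applications.

\section{Pluricanonical forms of finite mass}\label{s1}

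In Section \ref{s1.1} we prove a B\'ezout inequality for a ring of pluricanonical
forms on $X$. In Section \ref{s1.2} we produce elements of this ring and show that its
field of fractions is an algebraic function field.

We assume \eqref{0.1} throughout, and write
\[
dd^c=\sqrt{-1}\,\partial\db,\qquad \Delta=\tr_\om dd^c,\qquad \theta=-\Ric(\om).
\]
Thus $0<\theta\leqslant C_0\om$, and $\theta$ is the curvature form of the metric
$|\cdot|$ induced by $\om$ on $K_X$. Let $r$ be the distance to a fixed point. For
$\rho\geqslant1$ set $\chi_\rho=\max(0,\min(1,2-r/\rho))$. This function has compact
support and $|d\chi_\rho|\leqslant1/\rho$.

\subsection{A B\'ezout inequality}\label{s1.1}

If $s=f\,(dz_1\wedge\dots\wedge dz_n)^{\otimes p}$ locally, the measure
$\mu_s=|s|^{2/p}\om^n$ is a universal constant times $|f|^{2/p}$ times Lebesgue
measure. It therefore makes sense on any complex manifold $M$. Set
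\begin{equation}\label{1.1}
R_p(M)=\Big\{s\in H^0(M,K_M^p):\int_M\mu_s<\infty\Big\},\qquad R_p=R_p(X).
\end{equation}
These are vector spaces, and $R_p(M)\cdot R_q(M)\subset R_{p+q}(M)$ by H\"older's
inequality. As $X$ has finite volume, $R_p$ contains the $L^2$ holomorphic sections of
$K_X^p$. We shall use the following consequence of the submean inequality. A
holomorphic $p$-canonical form on the complement of a divisor, whose mass is finite
near the divisor, has poles of order at most $p-1$ along it. The converse holds if the
divisor has normal crossings.

\begin{lemma}\label{t1.1}
For $s\in R_p$ there is $C>0$ with $\log|s|\leqslant C(1+r)$.
\end{lemma}

\begin{proof}
We have $dd^c\log(|s|^2+1)\geqslant-p\theta$. So the integrable function
$u=(|s|^2+1)^{1/p}$ satisfies $\Delta u\geqslant-nC_0u$. The mean value inequality for
manifolds with Ricci curvature bounded below (cf.\ \cite[\S 1]{LT}) gives
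$u(x)\leqslant C\vol(B(x,1))^{-1}\int_{B(x,1)}u\,\om^n$. By the Bishop--Gromov inequality,
$\vol(B(x,1))\geqslant e^{-C(1+r(x))}$.
\end{proof}

\begin{lemma}\label{t1.2}
Let $T$ be a smooth closed positive $(n-1,n-1)$-form with $\int_XT\wedge\om<\infty$.
Let $\psi$ be a smooth function with $-C\leqslant\psi\leqslant C(1+r)$ and
$dd^c\psi\geqslant-C\om$. Then $dd^c\psi\wedge T$ is integrable and its integral is zero.
\end{lemma}

\begin{proof}
We may assume $\psi\geqslant0$. Put
$I=\int\chi_\rho^2\sqrt{-1}\,\partial\psi\wedge\db\psi\wedge T$. On the support of
$\chi_\rho$ we have $\psi\leqslant C\rho$. Integration by parts and the Cauchy--Schwarz
inequality give $I\leqslant C\rho+CI^{1/2}$, hence $I\leqslant C\rho$. Another
integration by parts gives
\[
\Big|\int\chi_\rho^2\,dd^c\psi\wedge T\Big|\leqslant C\rho^{-1}I^{1/2}
\longrightarrow0\qquad(\rho\to\infty).
\]
Now apply monotone convergence to $(dd^c\psi+C\om)\wedge T$.
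\end{proof}

Given $s_0,\dots,s_N\in R_p$, not all zero, consider the closed positive current
$\gamma=p\theta+dd^c\log\sum_j|s_j|^2$. On the set $X^\circ$ where the $s_j$ do not all
vanish, $\gamma$ is the pull-back of the Fubini--Study form by $[s_0:\dots:s_N]$.

\begin{prop}\label{t1.3}
For $1\leqslant k\leqslant n$,
\begin{equation}\label{1.2}
\int_X\gamma\wedge\om^{n-1}\leqslant p\int_X\theta\wedge\om^{n-1},\qquad
\int_{X^\circ}\gamma^k\wedge\om^{n-k}\leqslant p^k\int_X\theta^k\wedge\om^{n-k}.
\end{equation}
Moreover $\dim R_p\leqslant Cp^n$, with $C$ independent of $p$.
\end{prop}

\begin{proof}
The form $\gamma_\var=p\theta+dd^c\log(\sum_j|s_j|^2+\var)$ is smooth and semipositive.
By Lemmas \ref{t1.1} and \ref{t1.2} and induction on $k$,
\[
\int_X\gamma_\var^k\wedge\theta^l\wedge\om^{n-k-l}
=p^k\int_X\theta^{k+l}\wedge\om^{n-k-l}<\infty .
\]
Letting $\var\to0$ gives \eqref{1.2}. For a single section, the first inequality
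bounds the mass of its divisor by $Cp$. By Lelong's inequality, a nonzero element of
$R_p$ then vanishes to order at most $Cp$ at a fixed point. Hence $R_p$ injects into a
space of jets of dimension $O(p^n)$.
\end{proof}

\subsection{The Bergman kernel and the function field}\label{s1.2}

Let $B_p(x)$ be the Bergman kernel function of $K_X^p$, that is, the supremum of
$|s(x)|^2$ over holomorphic sections of $L^2$ norm one. We need only the following
weak form of its asymptotics, which does not require uniform positivity of $\theta$.

\begin{lemma}\label{t1.4}
For a finite set $F\subset X$ and $p$ large, the $1$-jets along $F$ of $L^2$
holomorphic sections of $K_X^p$ can be prescribed arbitrarily. For each $x\in X$,
$\liminf_pB_p(x)^{1/p}\geqslant1$.
\end{lemma}

\begin{proof}
Let $\phi$ have compact support, be smooth outside $F$, and equal $(n+1)\log|z|^2$ in
coordinates centered at each point of $F$. For $p$ large,
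$(p-1)\theta+dd^c\phi\geqslant\theta$. Let $\tilde s$ be a smooth compactly supported
section of $K_X^p$, holomorphic near $F$. The $L^2$ estimate on complete K\"ahler
manifolds \cite{De82} gives $u$ with $\db u=\db\tilde s$ and
$\int|u|^2e^{-\phi}\om^n\leqslant\int|\db\tilde s|_\theta^2\,e^{-\phi}\om^n$. Then
$\tilde s-u$ is holomorphic, square integrable, and has the same $1$-jets as $\tilde s$
along $F$.

For the second assertion, let $e$ be a holomorphic frame of $K_X$ near $x$ with
$|e(x)|=1$. Take $\tilde s=\chi e^{\otimes p}$, where the cut-off function $\chi$ is
supported in $\{|e|^2\leqslant1+\delta\}$. We get
$B_p(x)\geqslant c_\delta(1+\delta)^{-p}$ for every $\delta>0$.
\end{proof}

\begin{lemma}\label{t1.5}
If $s_0\not\equiv0,s_1,\dots,s_n$ are $L^2$ holomorphic sections of $K_X^p$, then their
Wronskian $W=s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)$ belongs to $R_{(n+1)p+1}$.
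\end{lemma}

\begin{proof}
Multiply the identity $\Delta|s_j|^2=|\nabla s_j|^2-p(\tr_\om\theta)|s_j|^2$ by
$\chi_\rho^2$ and integrate by parts. This shows that $\nabla s_j\in L^2$. The section
$W$ is holomorphic, and $|W|\leqslant C\sum_j|s_j|\prod_{i\neq j}|\nabla s_i|$. So
$|W|^{2/(n+1)}$ is integrable, and we conclude since the volume is finite.
\end{proof}

Let $\mK$ be the field of meromorphic functions $s/s'$ with $s,s'\in R_p$ for some $p$
and $s'\neq0$.

\begin{prop}\label{t1.6}
Let $s_0,\dots,s_n\in R_p$ be such that the functions $f_j=s_j/s_0$ are algebraically
independent. Then $\mK$ is a finite extension of $\bC(f_1,\dots,f_n)$.
\end{prop}

\begin{proof}
Let $g=t_1/t_0$ with $t_0,t_1\in R_q$, and suppose that $1,g,\dots,g^{d-1}$ are
linearly independent over $\bC(f_1,\dots,f_n)$. Multiply the monomials of degree $m$ in
$s_0,\dots,s_n$ by $t_0^{d-1-i}t_1^i$ for $0\leqslant i<d$. The resulting elements of
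$R_{mp+(d-1)q}$ are linearly independent, so $d\binom{m+n}{n}\leqslant C(mp+dq)^n$.
Letting $m\to\infty$ gives $d\leqslant n!\,Cp^n$. Thus every element of $\mK$ is algebraic
of bounded degree, and the primitive element theorem applies.
\end{proof}

\section{The algebraic structure}\label{s2}

In Section \ref{s2.1} we cover $X$ by open sets which embed in affine varieties. The
complement of the image is studied in Section \ref{s2.2}. In Section \ref{s2.3} we show
that the image is Zariski open, and we glue these open sets into a scheme.

\subsection{Charts}\label{s2.1}

\begin{defn}\label{t2.1}
Let $s_0,\dots,s_n$ be $L^2$ holomorphic sections of some $K_X^p$, with Wronskian
$W\not\equiv0$, and put $\sigma=s_0W$. The set $U=\{\sigma\neq0\}$ is called a
\emph{chart}.
\end{defn}

By Lemma \ref{t1.4}, the charts cover $X$. Fix a chart $U$. The map
$f=(s_1/s_0,\dots,s_n/s_0):U\to\bC^n$ is locally biholomorphic. Let $\mA$ be the
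integral closure of $\bC[f_1,\dots,f_n]$ in $\mK$. Then $Y=\Spec\mA$ is a normal affine
variety, finite over $\bC^n$. An integral equation for $g\in\mA$ gives
$|g|\leqslant C\max(1,|f|)^m$, that is, $|gs_0^m|\leqslant C\max_j|s_j|^m$, for all large
$m$. By Riemann's extension theorem,
\begin{equation}\label{2.1}
g\,s_0^m\in R_{mp}\qquad\text{for $g\in\mA$ and $m$ large.}
\end{equation}
In particular the elements of $\mA$ are holomorphic on $U$, and $f$ lifts to a
holomorphic map $\iota:U\to Y$.

\begin{lemma}\label{t2.2}
The map $\iota$ is biholomorphic onto an open subset of the smooth locus of $Y$.
\end{lemma}

\begin{proof}
Composing $\iota$ with a local inverse of $f$ gives a local section of $Y\to\bC^n$. Its
image is an $n$-dimensional submanifold, which is open in $Y$ because $Y$ is locally
irreducible. So $\iota$ is locally biholomorphic. If $\iota(y)=\iota(y')$, every element
of $\mK$ holomorphic at $y$ and $y'$ takes the same value at both points. By Lemma
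\ref{t1.4}, $y=y'$.
\end{proof}

We identify $U$ with $\iota(U)$. Since $df_1\wedge\dots\wedge df_n=W/s_0^{n+1}$, Lemma
\ref{t1.5} shows that each element of $R_q$ is a rational $q$-canonical form on $Y$.

A \emph{model} will mean a projective manifold $Z$ which shares with $Y$ a Zariski open
subset containing $U$. Models exist by Hironaka's theorem. Let $Z$ be a model and
$x\in U$. Choose a projective embedding $[t_0:\dots:t_N]$ of $Z$ with $t_0(x)\neq0$, and
let $\om_Z$ be the induced Fubini--Study form. Write $t_j/t_0=g_j/g_0$ with $g_j\in\mA$
and $g_0(x)\neq0$. By \eqref{2.1}, for $m$ large the sections $\tau_j=\sigma s_0^mg_j$
lie in the same space $R_q$. They vanish on $X\smallsetminus U$, and $\tau_0(x)\neq0$.
Set
\begin{equation}\label{2.2}
\Psi=\log\sum_j|\tau_j|^2,\qquad U'=\{\Psi>-\infty\}\subset U .
\end{equation}
On $U'$ we have $q\theta+dd^c\Psi=\om_Z$.

\subsection{The complement of a chart}\label{s2.2}

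\begin{lemma}\label{t2.3}
For every model $Z$, the set $Z\smallsetminus U$ has measure zero.
\end{lemma}

\begin{proof}
Let $\kappa$ be a smooth function with values in $[0,1]$, equal to $0$ on
$(-\infty,-2]$ and to $1$ on $[-1,\infty)$. The function $u=\chi_\rho\,\kappa(\Psi/k)$
has compact support in $U'$, so it extends by zero to a Lipschitz function on $Z$. Its
Dirichlet integral for $\om_Z$ is at most
\[
\frac{C}{\rho^2}\int_{U'}\om\wedge\om_Z^{n-1}
+\frac{C}{k^2}\int_{\{r\leqslant2\rho,\ \Psi>-2k\}}
\sqrt{-1}\,\partial\Psi\wedge\db\Psi\wedge\om_Z^{n-1}.
\]
The first integral is finite by \eqref{1.2}. To estimate the second, principalize the
ideal $(\tau_j)$ over a neighborhood of $\{r\leqslant2\rho\}$. Then $\om_Z$ becomes
smooth and $\Psi$ has logarithmic poles along a normal crossing divisor, so the integral
is $O(k)$ for fixed $\rho$.

Let $\rho\to\infty$ and choose $k=k(\rho)$ large enough. The functions $u$ converge
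pointwise to the characteristic function of $U'$, and their Dirichlet integrals tend to
zero. By the Poincar\'e inequality on $Z$, this characteristic function is constant
almost everywhere.
\end{proof}

It follows that each $s\in R_q$ has finite mass on $Z$. So on every projective manifold
birational to $Y$,
\begin{equation}\label{2.3}
\text{the elements of $R_q$ have poles of order at most $q-1$.}
\end{equation}

\begin{lemma}\label{t2.4}
Only finitely many prime divisors of a model $Z$ are disjoint from $U$.
\end{lemma}

\begin{proof}
An element $t\in R_q(U)$ has poles of order less than $q$ along $X\smallsetminus U$. So
multiplication by $\sigma^q$ maps $R_q(U)$ injectively into some $R_{q'}$, and
$\dim R_q(U)<\infty$ for each $q$.

Suppose that $D_1,D_2,\dots$ are distinct prime divisors disjoint from $U$. We may
assume that they all meet the common open subset of $Z$ and $Y$. As $Y\to\bC^n$ is
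finite, after permuting the $f_j$ and passing to a subsequence we may also assume that
$df_2\wedge\dots\wedge df_n$ does not vanish identically on any $D_i$.

Split the sequence into disjoint blocks of $1+\dim H^1(Z,\Omega^1_Z)$ divisors. For each
block there is a nontrivial relation $\sum a_ic_1(D_i)=0$ in $H^1(Z,\Omega^1_Z)$. This
means that there is a rational $1$-form $\eta$ which is locally
$\sum a_i\,d\log h_i$ plus a holomorphic form, where $h_i$ is an equation of $D_i$.
Consider the $(np+1)$-canonical form
\[
\Theta=(\eta\wedge df_2\wedge\dots\wedge df_n)\otimes s_0^n
=\Big(\eta\wedge\frac{df_2}{f_2}\wedge\dots\wedge\frac{df_n}{f_n}\Big)\otimes
s_0s_2\cdots s_n .
\]
It is holomorphic on $U$. Pass to a log resolution of all the divisors involved. There
the last bracket has at most simple poles, and $s_0s_2\cdots s_n$ has poles of order at
most $np-1$ by \eqref{2.3}. Hence $\Theta\in R_{np+1}(U)$.

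The form $\eta\wedge df_2\wedge\dots\wedge df_n$ has a pole along each $D_i$ with
$a_i\neq0$, and none along the divisors of the other blocks. So the forms $\Theta$
attached to different blocks are linearly independent. This contradicts
$\dim R_{np+1}(U)<\infty$.
\end{proof}

Let $D$ be the union of the prime divisors disjoint from $U$. After blowing up $Z$
outside $U$, we may assume that $D=\sum_kD_k$ has simple normal crossings and that
$Z\smallsetminus D$ is Zariski open in $Y$. The polar divisor of $s\in R_q$ is disjoint
from $U$, so \eqref{2.3} gives
\begin{equation}\label{2.4}
R_q\subset H^0\big(Z,q(K_Z+D)-D\big).
\end{equation}
Let $e_k$ be the canonical section of $\mO(D_k)$, with a smooth metric such that
$|e_k|<1$. Fix a smooth volume form $dv_Z$, and put $dv_D=dv_Z/\prod_k|e_k|^2$.

\begin{lemma}\label{t2.5}
There is $C>0$ such that $\om^n\leqslant C\,dv_D$ on $U$.
\end{lemma}

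\begin{proof}
Let $s$ be a holomorphic section of $K_X^q$ of $L^2$ norm one. By \eqref{2.4},
$u=\log(\mu_s/dv_D)$ is quasi-plurisubharmonic on $Z$, with $dd^cu\geqslant-C\om_Z$ and
$C$ independent of $s$ and $q$. So $\sup_Zu$ exceeds the mean of $u$ by at most a uniform
constant. By Lemma \ref{t2.3} and H\"older's inequality,
$\int_Ze^udv_Z\leqslant\int_X\mu_s\leqslant C$. Jensen's inequality now gives
$u\leqslant C$. Taking the supremum over $s$, we obtain
$B_q^{1/q}\om^n\leqslant C\,dv_D$ on $U$. Let $q\to\infty$ and use Lemma \ref{t1.4}.
\end{proof}

\subsection{Charts are quasi-affine}\label{s2.3}

We use the maximum principle of Omori and Yau \cite{Y75} in the following standard form.

\begin{lemma}\label{t2.6}
Let $F\geqslant0$ be continuous on $X$ and smooth on $\{F>0\}$. Suppose that
$\Delta\log F\geqslant cF^a-C$ on $\{F>0\}$, with $a,c>0$. Then $F$ is bounded.
\end{lemma}

\begin{proof}
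Let $G$ be a smooth nondecreasing function of $F$, constant for $F$ near $0$ and equal to
$-(1+F)^{-a/2}$ for $F\geqslant1$. If $F$ is unbounded, there are points $x_j$ with
$F(x_j)\to\infty$, $|dG|(x_j)\to0$ and $\limsup\Delta G(x_j)\leqslant0$. At these points
\[
\frac a2\,\frac{\Delta F}{(1+F)^{1+a}}\leqslant(1+F)^{-a/2}\Delta G+C|dG|^2\leqslant o(1).
\]
This contradicts $\Delta F\geqslant cF^{1+a}-CF$.
\end{proof}

\begin{thm}\label{t2.7}
Every chart $U$ is Zariski open in $Y$.
\end{thm}

\begin{proof}
Fix $x\in U$. Take $(Z,D)$ as in \eqref{2.4}, and $\tau_j\in R_q$, $\Psi$, $U'$ as in
\eqref{2.2} for this model.

We first show that $\Psi$ is bounded above. Put $b=\delta\sum_k|e_k|^{2/q}$. For
$\delta>0$ small, on $Z\smallsetminus D$ we have
\[
\om_b:=\frac1q\,\om_Z+dd^cb\geqslant
c\,\om_Z+c\sum_k|e_k|^{2/q-2}\sqrt{-1}\,\nabla e_k\wedge\ov{\nabla e_k}.
\]
As $D$ has normal crossings, $\om_b^n\geqslant c\prod_k|e_k|^{2/q}dv_D$. By \eqref{2.4},
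the volume form $e^{\Psi/q}\om^n$ is at most $C\prod_k|e_k|^{2/q}dv_D$. Let
$F=e^{\Psi/q+b}$ on $U'$, and $F=0$ elsewhere. Then $F$ is continuous on $X$, and on $U'$,
\[
\Delta\log F=\tr_\om\om_b-\tr_\om\theta\geqslant n(\om_b^n/\om^n)^{1/n}-nC_0
\geqslant cF^{1/n}-nC_0 .
\]
By Lemma \ref{t2.6}, $\Psi\leqslant C$.

Next put $u=\tr_\om\om_Z$ on $U'$. The Chern--Lu inequality (cf.\ \cite{Y78}) gives
$\Delta\log u\geqslant-C_0-C_1u$, where $C_1>0$ bounds the curvature of $\om_Z$. Also
$\Delta\Psi\geqslant u-C$. Hence $G=u\,e^{(C_1+2)\Psi}$ satisfies
$\Delta\log G\geqslant u-C\geqslant cG-C$. Since $u\leqslant e^{-\Psi}\sum_j|\nabla\tau_j|^2$,
the function $G$ extends continuously by zero to $X$. By Lemma \ref{t2.6},
\begin{equation}\label{2.5}
\tr_\om\om_Z\leqslant C\,e^{-(C_1+2)\Psi}\quad\text{on }U'.
\end{equation}

Let $V\subset Z\smallsetminus D$ be the set where the regular form $\tau_0$ does not
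vanish. It is a Zariski neighborhood of $x$, and it suffices to prove that $V\subset U$.
If not, there is a smooth path $\ell:[0,1]\to V$ with $\ell([0,1))\subset U$ and
$\ell(1)\notin U$. Along $\ell([0,1))$ we have $\mu_{\tau_0}\geqslant c\,dv_Z$, and
$\om^n\leqslant C\,dv_Z$ by Lemma \ref{t2.5}. Hence $\Psi\geqslant-C$ there, and
\eqref{2.5} gives $\om\geqslant c\,\om_Z$. Together with the bound on $\om^n$, this gives
$\om\leqslant C\om_Z$ along the path.

So the path has finite length for $\om$, and by completeness it converges to a point
$y\in X$. Since $\Psi(y)\geqslant-C$, we have $y\in U$. Then $\ell(1)=y\in U$, a
contradiction.
\end{proof}

\begin{cor}\label{t2.8}
The charts make $X$ a smooth separated scheme, locally of finite type over $\bC$, with
function field $\mK$. Moreover:
\begin{itemize}
\item[(i)] every finite union of charts is quasi-projective;
\item[(ii)] if $V\subset X$ is Zariski closed and $y\notin V$, some $R_q$ contains a
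section which vanishes on $V$ and not at $y$.
\end{itemize}
\end{cor}

\begin{proof}
The elements of $R_q$ are rational and holomorphic on each chart, hence regular there. So
the intersection of two charts is Zariski open in both. The transition map is birational
and biholomorphic, hence an isomorphism of varieties. The scheme thus obtained is
separated because $X$ is Hausdorff.

Let $X'$ be a finite union of charts. For $q$ sufficiently divisible, $R_q$ defines a
morphism from $X'$ to a projective space. On each of the charts, the \'etale map $f$
factors through this morphism. So the morphism is quasi-finite, and Zariski's main
theorem gives (i). For (ii), take a chart $U\ni y$ and $g\in\mA$ vanishing on $V\cap U$
but not at $y$. Then $\sigma gs_0^m$ has the required properties for $m$ large.
\end{proof}

\section{Finiteness}\label{s3}

It remains to decide when finitely many charts cover $X$. In Section \ref{s3.1} we treat
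codimension one by means of monomial valuations. Sections \ref{s3.2} and \ref{s3.3}
contain the two tools needed in higher codimension. The proofs of the main theorems are
completed in Sections \ref{s3.4} and \ref{s3.5}.

Let $X'$ be a nonempty finite union of charts, and put $S=X\smallsetminus X'$. By
Corollary \ref{t2.8} and Hironaka's theorem, we can write
\begin{equation}\label{3.1}
X'=Z\smallsetminus D,\qquad L=K_Z+D,
\end{equation}
with $Z$ a projective manifold and $D=\sum_kD_k$ a reduced simple normal crossing divisor.
Then $R_q\subset R_q(X')=H^0(Z,qL-D)$, with equality if $S$ has codimension at least two.
The divisor $L$ is big, since ratios of its pluricanonical sections generate $\mK$.

The proof of Lemma \ref{t2.5} gives $\om^n\leqslant C\,dv_D$ on $X'$. Therefore
\begin{equation}\label{3.2}
\varphi=\log(\om^n/dv_D)
\end{equation}
extends to a quasi-plurisubharmonic function on $Z$. It defines a singular metric on $L$
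whose curvature is a positive current, equal to $\theta$ on $X'$.

\subsection{Monomial valuations}\label{s3.1}

By a \emph{valuation} we mean $w=c\ord_E$, where $E$ is a prime divisor over $Z$ and $c$
is a positive integer. Its log discrepancy over $Z$ is denoted by $A_Z(w)$. We put
$a(w)=A_Z(w)-w(D)$, a nonnegative integer.

Take a stratum of $D$, that is, a connected component of some $D_{k_1}\cap\dots\cap D_{k_l}$,
with local equations $z_1,\dots,z_l$ and coordinates $y$ along it. The \emph{monomial}
valuation with positive integer weights $v=(v_1,\dots,v_l)$ is
\[
w\Big(\sum_\alpha c_\alpha(y)z^\alpha\Big)=\min\{\langle\alpha,v\rangle:c_\alpha\not\equiv0\}.
\]
A valuation $w$ centered in $D$ has a \emph{retraction} $\ov w$. This is the monomial
valuation on the smallest stratum containing the center of $w$, with weights $w(D_k)$. We
have $\ov w\leqslant w$ on the local ring at the center of $w$, and $a(w)=0$ if and only if
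$w=\ov w$ \cite[\S\S 4--5]{JM}. Lelong numbers are normalized so that $\log|z|^2$ has
Lelong number one. For $\psi$ quasi-plurisubharmonic, $w(\psi)$ is $c$ times the generic
Lelong number along $E$ of the pull-back of $\psi$.

Suppose now that $w$ has a center on $X$. Its log discrepancy $A_X(w)$ is a positive
integer. By separatedness, the center on $X$ lies in $S$ exactly when the center on $Z$
lies in $D$. Let $\Omega$ be a generator of $L$ at the center on $Z$. As a rational section
of $K_X$, it has $w(\Omega)=a(w)-A_X(w)$. Hence, regarding $s\in R_q$ as a section of
$K_X^q$,
\begin{equation}\label{3.3}
w(s)=w(s/\Omega^q)-q\big(A_X(w)-a(w)\big),\qquad w(\varphi)=A_X(w)-a(w).
\end{equation}
The function $s/\Omega^q$ is regular at the center on $Z$ and vanishes on $D$. Choosing $s$
with $w(s)=0$, we see that
\begin{equation}\label{3.4}
0\leqslant a(w)<A_X(w)\qquad\text{if the center of $w$ on $X$ lies in $S$.}
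\end{equation}

\begin{lemma}\label{t3.1}
Let $w_1,w_2,\dots$ be monomial valuations with centers $V_1,V_2,\dots$ on $X$, and suppose
that $A_X(w_i)$ is bounded. Then $V_j\subset V_i$ for some $i\neq j$.
\end{lemma}

\begin{proof}
We may assume that all the $w_i$ belong to the same stratum and have the same log
discrepancy over $X$. Dickson's lemma states that every infinite sequence in $\bN^l$
contains two terms which are comparable coordinate by coordinate. So for some $i\neq j$ we
have $w_i\leqslant w_j$ on the local ring of the stratum. By \eqref{3.3},
$w_i(s)\leqslant w_j(s)$ for all $q$ and $s\in R_q$. Thus every such section vanishing on
$V_i$ vanishes on $V_j$, and Corollary \ref{t2.8}(ii) gives $V_j\subset V_i$.
\end{proof}

\begin{prop}\label{t3.2}
The set $S$ has only finitely many components of codimension one.
\end{prop}

\begin{proof}
If $E$ is such a component, then $A_X(\ord_E)=1$, so $a(\ord_E)=0$ by \eqref{3.4}. Hence
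$\ord_E$ is monomial. Distinct prime divisors are never nested, so Lemma \ref{t3.1}
applies.
\end{proof}

Add to $X'$ one chart meeting each of these components. The new complement has codimension
at least two, and \emph{this proves the first assertion of Theorem \ref{t0.2}}. The same
operation gives the following reduction.

\begin{lemma}\label{t3.3}
Suppose that for every $X'$ the set $S$ has finitely many components of maximal dimension.
Then $X$ is quasi-projective.
\end{lemma}

\begin{proof}
Adding a chart through a point of each such component lowers $\dim S$. After finitely many
steps $S$ is empty, and Corollary \ref{t2.8}(i) applies.
\end{proof}

\subsection{Multiplier ideals near the boundary}\label{s3.2}

For $\psi$ quasi-plurisubharmonic on $Z$, let $\mI(\psi)$ be the ideal of germs $g$ such
that $|g|^2e^{-\psi}$ is locally integrable. For an ideal $\fc$, we write $|\fc|^2$ for the
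sum of the squared moduli of local generators. We recall five facts (cf.\ \cite{De12}).
\begin{itemize}
\item[(I1)] $w(\mI(\psi))\geqslant w(\psi)-A_Z(w)$ for every valuation $w$.
\item[(I2)] Locally, $\psi\leqslant\log|\mI(\psi)|^2+O(1)$.
\item[(I3)] Given $C$, there is a line bundle $M$ such that $M\otimes\mI(\psi)$ is globally
generated whenever $dd^c\psi\geqslant-C\om_Z$. This follows from Nadel vanishing.
\item[(I4)] (Ohsawa--Takegoshi.) If $H=\{z_1=0\}$ is a smooth hypersurface and $0<\delta<1$,
then $\mI(\psi|_H)\subset\mI(\psi+(1-\delta)\log|z_1|^2)\cdot\mO_H$.
\item[(I5)] (Subadditivity \cite{DEL}.) On any complex manifold,
$\fc\subset\mI(\frac1k\log|\fc|^2)^k$ for every ideal $\fc$ and $k\geqslant1$.
\end{itemize}

By (I1), $\frac1lw(\mI(l\varphi))$ approximates $w(\varphi)$ with error at most $A_Z(w)/l$.
This is not enough for us, since $A_Z$ is unbounded on the valuations we have to consider.
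The next result requires only a bound on $a(w)$.

\begin{prop}\label{t3.4}
Let $w_i$ be a sequence of valuations such that $a(w_i)$ is bounded and $w_i(\varphi)$ takes
finitely many values. For every $\var>0$ there is $l\geqslant1$ such that
\begin{equation}\label{3.5}
w_i(\varphi)-\tfrac1l\,w_i\big(\mI(l\varphi)\big)<\var\qquad\text{for infinitely many $i$.}
\end{equation}
\end{prop}

\begin{proof}
Passing to a subsequence, we may assume that $w_i(\varphi)=\lambda$ is constant, and that
for each $k$ the sequence $w_i(D_k)$ is constant or tends to infinity. Let $D_\infty$ be the
sum of the components of the second kind, $e$ its canonical section, and $Z_\infty$ the
intersection of these components. If there are none, $Z_\infty=Z$. The ideal $\fp$ of the
smooth subvariety $Z_\infty$ satisfies $w_i(\fp)\to\infty$. There is a constant $C_1$ with
$A_Z(w_i)-w_i(D_\infty)\leqslant C_1$.

Suppose that \eqref{3.5} fails for all $l$. Then, for each $l$,
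\begin{equation}\label{3.6}
w_i(\mI(l\varphi))\leqslant l(\lambda-\var)\qquad\text{for all large $i$.}
\end{equation}
Fix $m\geqslant1$. The ideals $\fa_\delta=\mI(m\varphi+(1-\delta)\log|e|^2)$ decrease as
$\delta\downarrow0$. By (I3), they are determined by subspaces of one finite-dimensional
space $H^0(Z,M)$. So there is $\delta_0\in(0,1)$ such that $\fa_\delta$ equals a fixed ideal
$\fa$ for $\delta\leqslant\delta_0$. Letting $\delta\to0$ in (I1) gives
\begin{equation}\label{3.7}
w_i(\fa)\geqslant m\lambda-C_1\qquad\text{for all $i$.}
\end{equation}

To bound $w_i(\fa)$ from above, let $k$ be large and put $l=(m+1)k$, $\fc=\mI(l\varphi)$,
and $\varphi_l=\frac1l\log|\fc|^2$ locally. Define
\[
\fd=\mI\big((m+1)\varphi_l+(1-\delta_0/2)\log|e|^2\big).
\]
We claim that $\fd\subset\fa$. The function $e^{l(\varphi_l-\varphi)}$ is locally
integrable. With $P=l/(l-m)$, H\"older's inequality gives locally
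\[
\int\frac{|g|^2e^{-m\varphi}}{|e|^{2(1-\delta_0)}}\leqslant
\Big(\int\frac{|g|^{2P}e^{-mP\varphi_l}}{|e|^{2P(1-\delta_0)}}\Big)^{1/P}
\Big(\int e^{l(\varphi_l-\varphi)}\Big)^{m/l}.
\]
For $k$ large, $mP\leqslant m+1$ and $P(1-\delta_0)\leqslant1-\delta_0/2$. So the right side
is finite for $g\in\fd$, which proves the claim.

Apply (I4) successively to the components of $D_\infty$. It shows that
$\fd\cdot\mO_{Z_\infty}$ contains the multiplier ideal on $Z_\infty$ of
$(m+1)\varphi_l=\frac1k\log|\fc|^2$. By (I5) on $Z_\infty$,
\[
\fc\subset\fd^k+\fp\subset\fa^k+\fp .
\]
This inclusion is trivial on the components of $Z_\infty$ where $\fc$ vanishes identically.
Hence $w_i(\fc)\geqslant\min(k\,w_i(\fa),w_i(\fp))$. Since $w_i(\fp)\to\infty$, \eqref{3.6}
gives $w_i(\fa)\leqslant(m+1)(\lambda-\var)$ for large $i$. Comparing with \eqref{3.7}, we
find $(m+1)\var\leqslant\lambda+C_1$. This is false for $m$ large.
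\end{proof}

\subsection{An extension lemma}\label{s3.3}

Consider the following property of $X$, where $\var_0>0$.
\begin{itemize}
\item[(G)] Let $h_k:\{|\zeta|<\rho_k\}\to X$ be holomorphic maps with $\rho_k\to\infty$,
$h_k(0)\to x\in X$ and $\int h_k^*\theta\leqslant2\pi\var_0$. Then $h_k$ converges to the
constant map $x$, uniformly on compact subsets of $\bC$.
\end{itemize}

\begin{lemma}\label{t3.5}
Property {\rm(G)} holds for some $\var_0>0$ under the hypotheses of Theorem \ref{t0.1}. It
also holds if $X$ is Kobayashi hyperbolic.
\end{lemma}

\begin{proof}
In the first case, $u=|h_k'|^2_\om$ has integral at most $C\var_0$. The upper bound on the
holomorphic sectional curvature gives $\partial^2u/\partial\zeta\partial\ov\zeta\geqslant-Cu^2$.
For $\var_0$ small, Heinz's mean value inequality \cite[\S 4.3]{MS} gives
$u\leqslant C\rho_k^{-2}$ on $\{|\zeta|<\rho_k/2\}$. In the second case, the $h_k$ decrease
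the Kobayashi distance, and this distance induces the topology of $X$.
\end{proof}

\begin{prop}\label{t3.6}
Assume {\rm(G)}. Let $\Gamma$ be a holomorphic map from $\{0<|t|<\rho,\ |u|<\rho\}$ to $X$,
such that $\Gamma(t,0)\to x\in X$ as $t\to0$. Suppose that
\begin{itemize}
\item[(i)] $g\circ\Gamma$ is meromorphic near $0\in\bC^2$ for each $g\in\mK$ regular at $x$;
\item[(ii)] there is a plurisubharmonic function $\psi$ near $0$, with Lelong number
$\nu<\var_0$ at $0$, such that $dd^c\psi\geqslant\Gamma^*\theta$ on $\{t\neq0\}$.
\end{itemize}
Then $\Gamma$ extends to a holomorphic map from a neighborhood of $0$ to $X$.
\end{prop}

\begin{proof}
Let $g_1,\dots,g_N$ embed an affine neighborhood $U_0$ of $x$ as a closed subvariety of
$\bC^N$. We argue by induction on the number of point blow-ups needed to resolve the
meromorphic germ $G=[1:g_1\circ\Gamma:\dots:g_N\circ\Gamma]$. If $G$ is holomorphic at $0$,
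then $G(0)=x\in U_0$, and we are done. Otherwise blow up the origin, and let $E$ be the
exceptional curve.

Let $M(a,b)$ be the mean of $\psi$ on the torus $|t|^2=e^a$, $|u|^2=e^b$. It is convex and
nondecreasing in each variable. Consider the discs $\{t\}\times\{|u|^2<e^b\}$ with
$|t|^2=e^a$. By Jensen's formula, the mass of $dd^c\psi/2\pi$ on such a disc, averaged over
the argument of $t$, is at most
\[
M(a,b+1)-M(a,b)\leqslant M(a+1,b+1)-M(a,b).
\]
The right side tends to $\nu$ as $a\to-\infty$ with $b-a$ fixed. So there are $t_k\to0$ and
$\rho_k\to\infty$ such that the maps $h_k(\zeta)=\Gamma(t_k,t_k\zeta)$, $|\zeta|<\rho_k$,
satisfy the hypotheses of (G). They converge to $x$.

In the coordinates $(t,\zeta)=(t,u/t)$ on the blow-up, $E$ is $\{t=0\}$. A polar curve of
$g_j\circ\Gamma$, other than $E$, passing through a point $(0,\zeta_0)$ would meet
$\{t=t_k\}$ near $\zeta_0$ for $k$ large. This is impossible, because $\Gamma$ takes values
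in $U_0$ there. Nor is $E$ a polar curve, because $g_j\circ h_k$ converges. So $\Gamma$
extends holomorphically, with constant value $x$, along all of $E$ except possibly the
point $\zeta=\infty$.

Near that point use the coordinates $(t',u')=(t/u,u)$, and put
\[
\Gamma'(t',u')=\Gamma(t'u',u'),\qquad\psi'(t',u')=\psi(t'u',u')-\nu\log|u'|^2 .
\]
By what we have just shown, $\Gamma'$ is holomorphic for $t'\neq0$, and $\Gamma'(t',0)=x$.
The function $\psi'$ is plurisubharmonic, and $dd^c\psi'\geqslant\Gamma'^*\theta$ on
$\{t'\neq0\}$. Its mean on $|t'|^2=|u'|^2=e^a$ is
\[
M(2a,a)-\nu a\geqslant M(2a,2a)-\nu a=(\nu+o(1))\,a\qquad(a\to-\infty).
\]
So its Lelong number at the origin is at most $\nu$. By the induction hypothesis, $\Gamma'$
extends holomorphically to the origin. Thus the functions $g_j\circ\Gamma$ are holomorphic
near the whole of $E$, and they descend to holomorphic germs at $0$.
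\end{proof}

\subsection{Proof of Theorem \ref{t0.1}}\label{s3.4}

By Lemma \ref{t3.5}, the following statement implies both Theorem \ref{t0.1} and case (b)
of Theorem \ref{t0.2}.

\begin{thm}\label{t3.7}
If \eqref{0.1} and {\rm(G)} hold, then $X$ is quasi-projective.
\end{thm}

\begin{proof}
Suppose not. By Lemma \ref{t3.3}, for some $X'$ the set $S$ has infinitely many irreducible
components $S_1,S_2,\dots$. They form a locally finite family, so we can choose
$x_i\in S_i$ lying on no other component. Let $w_i=\ord_{x_i}$ be the order of vanishing at
$x_i$. Then $A_X(w_i)=n$. By \eqref{3.3} and \eqref{3.4}, $a(w_i)$ and $w_i(\varphi)$ are
integers between $0$ and $n$. By Proposition \ref{t3.4}, after passing to a subsequence
there is $l$ with
\begin{equation}\label{3.8}
w_i(\varphi)-\tfrac1l\,w_i(\mI(l\varphi))<\var_0\qquad\text{for all $i$.}
\end{equation}

As $\varphi$ is smooth on $X'$, the ideal $\mI(l\varphi)$ is trivial there. Choose a
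modification $\beta:Z'\to Z$, isomorphic over $X'$, which makes this ideal locally principal,
and such that $X'=Z'\smallsetminus D'$ is again of the form \eqref{3.1}. Let $\ov w_i$ be the
retraction of $w_i$ with respect to $(Z',D')$. We claim that
\begin{equation}\label{3.9}
\text{$\ov w_i$ has a center $V_i$ on $X$, and $x_i\in V_i$.}
\end{equation}

Fix $i$, and let $\gamma(t)$ be a general line through $x_i$ in local holomorphic
coordinates. Then $\gamma(t)\in X'$ for $t\neq0$, and $\gamma$ extends to an arc in $Z'$
through a general point $z^0$ of the center of $w_i$. The order along $\gamma$ agrees with
$w_i$ on any finite set of rational functions given in advance. Choose coordinates $(z,y)$
on $Z'$ centered at $z^0$, with $D'=\{z_1\cdots z_m=0\}$. Then $\gamma(t)=(z(t),y(t))$,
where $z_k(t)$ vanishes to order $w_i(z_k)>0$.

Let $h$ be a local generator of the pull-back of $\mI(l\varphi)$. By (I2),
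$\varphi\circ\beta-\frac1l\log|h|^2$ is bounded above near $z^0$. Adding a smooth function,
we obtain a plurisubharmonic function $\psi_0$ with $dd^c\psi_0=\theta$ outside $D'$. Along
$\gamma$ we have $\varphi=-\log|\Omega|^2+O(1)$, where $\Omega$ is a generator of $L$ at
$\beta(z^0)$ and its norm is taken in $K_X$. So the Lelong number of $\psi_0\circ\gamma$ at
$0$ is the left side of \eqref{3.8}.

For $\xi\in\bC^n$ small, consider the arc
\[
\gamma_\xi(t)=\big((1+\xi_1)z_1(t),\dots,(1+\xi_m)z_m(t),\
y(t)+(\xi_{m+1},\dots,\xi_n)\big).
\]
It lies in $X'$ for $t\neq0$. For fixed $\xi$, put $\Gamma(t,u)=\gamma_{u\xi}(t)$. This map
extends holomorphically to $Z'$, so it satisfies condition (i) of Proposition \ref{t3.6}. It
satisfies condition (ii) with $\psi=\psi_0\circ\Gamma$, because the Lelong number of $\psi$
at $0$ is at most that of its restriction to $\{u=0\}$. Therefore $\Gamma$ extends
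holomorphically to $X$ near $0$, with $\Gamma(0)=x_i$.

Now let $g\in\mK$ be nonzero and regular at $x_i$. Write $g$ as a quotient of two functions
regular at $z^0$, and expand both in powers of $z$. This shows that
$\ord_t(g\circ\gamma_\xi)=\ov w_i(g)$ for $\xi$ outside a proper analytic subset of a
neighborhood of $0$. Choose a line $\bC\xi$ not contained in this subset. Since
$g\circ\Gamma$ is holomorphic near $0$, we get $\ov w_i(g)\geqslant0$. Thus $\ov w_i$ is
nonnegative on the local ring of $x_i$, which proves \eqref{3.9}.

The center of $\ov w_i$ on $Z'$ lies in $D'$, so $V_i\subset S$. As $V_i$ is irreducible and
contains $x_i$, we have $V_i\subset S_i$. Take $s\in R_q$ with $s(x_i)\neq0$, and a generator
$\Omega'$ of $K_{Z'}+D'$ at the center of $w_i$. Formula \eqref{3.3} for the pair $(Z',D')$
gives
\[
q\,A_X(\ov w_i)=\ov w_i(s/\Omega'^q)\leqslant w_i(s/\Omega'^q)\leqslant qn .
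\]
By Lemma \ref{t3.1} for $(Z',D')$, there are $i\neq j$ with $V_j\subset V_i$. Then
$x_j\in S_i$, contrary to the choice of $x_j$.
\end{proof}

\subsection{End of the proof of Theorem \ref{t0.2}}\label{s3.5}

For case (c) we argue by the finiteness of homology, as in \cite{De85,MZ}. If $d=\dim S$, the
sequence of Borel--Moore homology groups with rational coefficients
\[
H^{BM}_{2d+1}(X')\longrightarrow H^{BM}_{2d}(S)\longrightarrow
H^{BM}_{2d}(X)\simeq H^{2n-2d}(X)
\]
is exact. The first group is finite-dimensional since $X'$ is quasi-projective, and the last
one is so by hypothesis. The middle group has one factor $\bQ$ for each $d$-dimensional
component of $S$. So Lemma \ref{t3.3} applies.

For case (d), let $S$ have codimension at least two, so that $R_q=H^0(Z,qL-D)$. A log minimal
model of $(Z,D)$ gives a smooth modification $\beta:Z'\to Z$ and a decomposition
$\beta^*L=P+N$ into $\bQ$-divisors. Here $P$ is nef and big, $N$ is effective, and
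$H^0(Z',qP)=H^0(Z,qL)$ for $q$ sufficiently divisible. We consider only such $q$. For
$s\in R_q$, let $\hat s$ be the corresponding section of $qP$.

Fix $x\in X$, put $w=\ord_x$, and let $c(x)$ be the generic point of the center of $w$ on
$Z'$. By \eqref{3.3}, there is a number $\kappa$, independent of $s$ and $q$, such that
\[
w(\hat s)=\ord_x(s)+q\kappa .
\]
Taking $s$ with $s(x)\neq0$ shows that $\kappa\geqslant0$. Fix a nonzero $s_1\in R_{q_1}$. As
$P$ is nef and big, for each $\var>0$ there are arbitrarily large $m$ and sections
$t\in H^0(Z',mP)$ with $w(t)\leqslant\var m$. Since $ts_1\in R_{m+q_1}$, we get
$(m+q_1)\kappa\leqslant\var m+w(\hat s_1)$. Hence $\kappa=0$.

It follows that $s(x)\neq0$ if and only if $\hat s$ does not vanish at $c(x)$. Each chart has
the form $\{s\neq0\}$ with $s$ of sufficiently divisible degree. So it is the preimage under
$c$ of a Zariski open subset of $Z'$. As $Z'$ is Noetherian, finitely many charts cover $X$.
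This proves (d).

Finally, Birkar \cite{Bi} proved that a projective log canonical pair $(Z,D)$ of dimension at
most five has a log minimal model if $K_Z+D$ is $\bQ$-linearly equivalent to an effective
divisor. Since $L$ is big, (a) follows from (d). \qed

\section{Applications}\label{s4}

In Section \ref{s4.1} we compute the volume in algebraic terms. In Section \ref{s4.2} we apply
Theorem \ref{t0.2} to two classes of hyperbolic manifolds.

\subsection{Volume and fundamental group}\label{s4.1}

\begin{thm}\label{t4.1}
Assume \eqref{0.1}, and let $(Z,D)$ be the pair constructed for Theorem \ref{t0.2}. Then
$\pi_1(X)$ is finitely presented, and
\begin{equation}\label{4.1}
\int_X\Big(\frac{-\Ric(\om)}{2\pi}\Big)^n=\vol(K_Z+D)
:=\limsup_{m\to\infty}\frac{n!}{m^n}\dim H^0\big(Z,m(K_Z+D)\big).
\end{equation}
\end{thm}

\begin{proof}
Removing an analytic set of codimension at least two does not change the fundamental group.
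So $\pi_1(X)=\pi_1(Z\smallsetminus D)$, which is finitely presented.

By \eqref{3.2}, the class $c_1(L)$ contains a closed positive current with absolutely
continuous part $\theta/2\pi$. By \cite{Bou}, the integral of the $n$-th power of this part is
at most $\vol(L)$.

Conversely, fix a nonzero $s_1\in R_{q_1}$, and apply \eqref{1.2} to a basis of
$s_1\cdot H^0(Z,mL)\subset R_{m+q_1}$. It shows that the moving self-intersection number of
$|mL|$ is at most $(m+q_1)^n\int_X(\theta/2\pi)^n$. The upper limit of these numbers divided
by $m^n$ is $\vol(L)$, by Fujita's approximation theorem \cite[\S 11.4]{La}.
\end{proof}

Hacon, McKernan and Xu \cite[Theorem 1.3]{HMX} proved that the numbers $\vol(K_Z+D)$, for
projective log canonical pairs of fixed dimension with $D$ reduced, satisfy the descending
chain condition. With \eqref{4.1}, this gives an analogue of the theorem of J{\o}rgensen and
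Thurston on the volumes of hyperbolic three-manifolds.

\begin{cor}\label{t4.2}
Fix $n$. The finite volumes of complete K\"ahler manifolds of dimension $n$ with
$\Ric(\om)=-\om$ form a well-ordered set. In particular, they have a positive lower bound
depending only on $n$.
\end{cor}

\subsection{Hyperbolic manifolds}\label{s4.2}

A bounded pseudoconvex domain $\Omega\subset\bC^n$ carries a complete K\"ahler--Einstein
metric of negative Ricci curvature, invariant under all its automorphisms \cite{CY,MY}.

\begin{cor}\label{t4.3}
The following connected manifolds are quasi-projective, in every dimension:
\begin{itemize}
\item[(i)] complete K\"ahler manifolds of finite volume whose holomorphic sectional curvature
lies between two negative constants;
\item[(ii)] quotients $\Omega/\Gamma$ of finite K\"ahler--Einstein volume, where $\Omega$ is a
bounded pseudoconvex domain and $\Gamma$ is a discrete group of automorphisms acting freely.
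\end{itemize}
\end{cor}

\begin{proof}
In case (i), Wu and Yau \cite{WY} construct a complete K\"ahler--Einstein metric of negative
Ricci curvature which is uniformly equivalent to the given metric. So \eqref{0.1} holds in both
cases. The manifold is Kobayashi hyperbolic, by the Schwarz lemma in case (i) and because
$\Omega$ is bounded in case (ii). Apply Theorem \ref{t0.2}(b).
\end{proof}

\begin{rem}\label{t4.4}
The lower Ricci bound in \eqref{0.1} is needed already for $n=1$. Let $\om_j$ be the
hyperbolic metric of $\bP^1\smallsetminus\{0,\infty,1/j\}$, and put
$\om=\sum_{j\geqslant1}2^{-j}\om_j$ on $X=\bC\smallsetminus\{0,1,1/2,1/3,\dots\}$. This metric
is complete and has finite area. By the convexity of the logarithm of a sum of exponentials and
the Cauchy--Schwarz inequality, its curvature is at most $-1$. But $X$ has infinite topological
type.
\end{rem}

\begin{thebibliography}{99}

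\bibitem{Bi} C.~Birkar, \emph{On existence of log minimal models}, Compos. Math. \textbf{146}
(2010), 919--928.

\bibitem{Bou} S.~Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math.
\textbf{13} (2002), 1043--1063.

\bibitem{CY} S.-Y.~Cheng and S.-T.~Yau, \emph{On the existence of a complete K\"ahler metric on
non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl.
Math. \textbf{33} (1980), 507--544.

\bibitem{De82} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e
vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete},
Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

\bibitem{De85} J.-P.~Demailly, \emph{Mesures de Monge--Amp\`ere et caract\'erisation
g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France \textbf{19}
(1985).

\bibitem{De12} J.-P.~Demailly, \emph{Analytic methods in algebraic geometry}, International
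Press, 2012.

\bibitem{DEL} J.-P.~Demailly, L.~Ein and R.~Lazarsfeld, \emph{A subadditivity property of
multiplier ideals}, Michigan Math. J. \textbf{48} (2000), 137--156.

\bibitem{HMX} C.~Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of
Math. \textbf{180} (2014), 523--571.

\bibitem{Ha} K.~Hashizume, \emph{On the non-vanishing conjecture and existence of log minimal
models}, Publ. Res. Inst. Math. Sci. \textbf{54} (2018), 89--104.

\bibitem{JM} M.~Jonsson and M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for
sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

\bibitem{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{LT} P.~Li and L.-F.~Tam, \emph{The heat equation and harmonic maps of complete
manifolds}, Invent. Math. \textbf{105} (1991), 1--46.

\bibitem{LMMQ} B.~Liu, X.~Ma, G.~Marinescu and X.~Qin, \emph{Strong transcendental holomorphic
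Morse inequality on compact K\"ahler manifolds}, arXiv:2612.11167.

\bibitem{MM} X.~Ma and G.~Marinescu, \emph{Generalized Bergman kernels on symplectic
manifolds}, Adv. Math. \textbf{217} (2008), 1756--1815.

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology},
2nd ed., Amer. Math. Soc., 2012.

\bibitem{Mok84} N.~Mok, \emph{An embedding theorem of complete K\"ahler manifolds of positive
bisectional curvature onto affine algebraic varieties}, Bull. Soc. Math. France \textbf{112}
(1984).

\bibitem{Mok89} N.~Mok, \emph{Compactification of complete K\"ahler surfaces of finite volume
satisfying certain curvature conditions}, Ann. of Math. \textbf{129} (1989), 383--425.

\bibitem{MY} N.~Mok and S.-T.~Yau, \emph{Completeness of the K\"ahler--Einstein metric on
bounded domains and the characterization of domains of holomorphy by curvature conditions},
Proc. Sympos. Pure Math. \textbf{39} (1983), 41--59.

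\bibitem{MZ} N.~Mok and J.-Q.~Zhong, \emph{Compactifying complete K\"ahler--Einstein manifolds
of finite topological type and bounded curvature}, Ann. of Math. \textbf{129} (1989), 427--470.

\bibitem{NT} A.~Nadel and H.~Tsuji, \emph{Compactification of complete K\"ahler manifolds of
negative Ricci curvature}, J. Differential Geom. \textbf{28} (1988), 503--512.

\bibitem{SY} Y.-T.~Siu and S.-T.~Yau, \emph{Compactification of negatively curved complete
K\"ahler manifolds of finite volume}, Ann. of Math. Stud. \textbf{102} (1982), 363--380.

\bibitem{WY} D.~Wu and S.-T.~Yau, \emph{Invariant metrics on negatively pinched complete
K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{33} (2020), 103--133.

\bibitem{Y75} S.-T.~Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure
Appl. Math. \textbf{28} (1975), 201--228.

\bibitem{Y78} S.-T.~Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math.
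\textbf{100} (1978), 197--203.

\bibitem{Y82} S.-T.~Yau, \emph{Problem section}, Ann. of Math. Stud. \textbf{102} (1982),
669--706.

\bibitem{Ye} S.-K.~Yeung, \emph{Compactification of K\"ahler manifolds with negative Ricci
curvature}, Invent. Math. \textbf{106} (1991), 13--25.

\end{thebibliography}

\end{document}
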